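\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Minimal mass blowup in every dimension]{Rigidity and stability of the minimal mass blowup solutions to the focusing, mass-critical NLS in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that in every dimension, an $L^2$ solution to the focusing, mass-critical nonlinear Schr\"odinger equation which has the mass of the soliton and does not scatter is a soliton or a pseudoconformal image of one. This was known for $d\le 15$. We also prove two results that are new in all dimensions, including $d=1$. The classification is stable, with a power rate, on both sides of the threshold mass. Below the threshold, the largest scattering size at mass $m$ is asymptotic to an explicit multiple of $(M(Q)-m)^{-1/2}$.
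\end{abstract}
\maketitle

\section{Introduction}
The focusing, mass-critical nonlinear Schr\"odinger equation in dimension $d\ge1$ is
\begin{equation}\label{nls}
iu_t+\Delta u+|u|^{4/d}u=0,\qquad u(0)=u_0\in L^2(\R^d).
\end{equation}
Throughout, $\alpha=4/d$, $p=2+\alpha$, and $F(z)=|z|^\alpha z$. The mass, the energy, and the scattering size on a time interval $J$ are
\[
M(u)=\|u\|_2^2,\qquad E(u)=\tfrac12\|\nabla u\|_2^2-\tfrac1p\|u\|_p^p,\qquad S_J(u)=\int_J\int|u|^p\,dx\,dt .
\]
Phase rotations, Galilean boosts, translations and scaling act on initial data through the group $G$ of unitary maps
\begin{equation}\label{group}
gf(x)=e^{i\gamma}e^{i\xi\cdot(x-X)}\lambda^{-d/2}f\Big(\frac{x-X}{\lambda}\Big).
\end{equation}
For $\beta\in\R$, the pseudoconformal transformation
\begin{equation}\label{pc}
\mathcal C_\beta u(t,x)=(1-\beta t)^{-d/2}e^{-\frac{i\beta|x|^2}{4(1-\beta t)}}\,u\Big(\frac{t}{1-\beta t},\frac{x}{1-\beta t}\Big),\qquad \beta t<1,
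\end{equation}
gives the solution with data $e^{-i\beta|x|^2/4}u_0$. All of these symmetries preserve the mass, and they preserve the scattering size on corresponding time intervals.

The local theory is as follows; see \cite{CW}, \cite{Ca}, \cite{TVZ}.
\begin{theorem}\label{lwp}
For $u_0\in L^2$ there is a unique maximal solution $u\in C(I;L^2)\cap L^p_{loc}(I;L^p)$ to \eqref{nls}. Its mass is conserved, as is its energy if $u_0\in H^1$.
\begin{enumerate}
\item If $S_+(u)=S_{[0,\sup I)}(u)$ is finite, then $\sup I=\infty$ and $u$ scatters forward in time. Otherwise $u$ is said to blow up forward in time, whether or not $\sup I$ is finite. The same applies backward in time.
\item If $S_J(u)\le L$, $t_0\in J$, and $\|v_0-u(t_0)\|_2\le c(L)$, then the solution with $v(t_0)=v_0$ exists on $J$, and
$\|u-v\|_{L^\infty_tL^2_x\cap L^p_{t,x}(J\times\R^d)}\le C(L)\|v_0-u(t_0)\|_2$.
\end{enumerate}
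\end{theorem}

Let $Q$ be the ground state, that is, the positive, radial, decaying solution to $\Delta Q+Q^{1+\alpha}=Q$. Weinstein \cite{W83} showed that $H^1$ solutions with $M(u)<M(Q)$ are global. Dodson \cite{D15} proved scattering for all $L^2$ solutions below this mass. More precisely,
\begin{equation}\label{Sm}
\mathcal S(m)=\sup\{S_I(u):M(u)\le m\}<\infty\qquad\text{for } m<M(Q).
\end{equation}
At the mass $M(Q)$, every solution with data in
\[
\cB=\{g(e^{-i\beta|x|^2/4}Q):g\in G,\ \beta\ge0\}=\{e^{-i\beta|x|^2/4}gQ:g\in G,\ \beta\ge0\}
\]
blows up forward in time. Up to the action of $G$, this solution is $\mathcal C_\beta(e^{it}Q)$, and it stays in $\cB$ throughout its lifespan. For $\beta=0$ it is a soliton. For $\beta>0$ it blows up in finite time and scatters backward in time.

A well-known conjecture asserts that there are no other blowup solutions of mass $M(Q)$. Merle \cite{M93} proved this for $H^1$ solutions that blow up in finite time. Radial solutions in dimensions $d\ge4$ that blow up in both time directions were treated in $H^1$ by Killip, Li, Visan and Zhang \cite{KLVZ}, and in $L^2$ by Li and Zhang \cite{LZ}. The best result for general data is due to Dodson.

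\begin{theorem}[\cite{D1} for $d=1$, \cite{D2} for $2\le d\le15$]\label{dodson}
If $d\le15$, $M(u_0)=M(Q)$, and $u$ blows up forward in time, then $u_0\in\cB$.
\end{theorem}

The nonlinearity becomes less smooth as $d$ grows, and the final step of \cite{D2} does not close when $d\ge16$. The same method was recently carried out for the Hartree equation in \cite{MMZ}. Our first result settles the conjecture in all dimensions.

\begin{theorem}\label{main}
Let $d\ge1$. If $u_0\in L^2(\R^d)$, $M(u_0)=M(Q)$, and $u$ blows up forward in time, then $u_0\in\cB$.
\end{theorem}

The second result shows that both hypotheses of Theorem \ref{main} need only hold approximately.

\begin{theorem}\label{stable}
Let $d\ge1$. If $u_0\in L^2(\R^d)$ and $M(u_0)\le2M(Q)$, then
\begin{equation}\label{stab}
\dist_{L^2}(u_0,\cB)\le C_d\Big(S_+(u)^{-1/9}+\big(M(u_0)-M(Q)\big)_+^{1/18}\Big).
\end{equation}
In particular, $S_+(u)\lesssim\dist(u_0,\cB)^{-9}$ whenever $M(u_0)\le M(Q)$.
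\end{theorem}

\begin{remark}
The exponents in \eqref{stab} are not claimed to be optimal. The data $e^{i\beta|x|^2/4}Q$, $\beta\searrow0$, for which $S_+=\|Q\|_p^p/\beta$, show that $1/9$ cannot be replaced by a number larger than $1$. We do not determine the best exponent.
\end{remark}

Tao, Visan and Zhang \cite{TVZ} raised the question of the size of $\mathcal S(m)$. Near a threshold, such questions have been studied for the energy-critical wave equation in \cite{DM} and for the intercritical NLS in \cite{Ma}. The third result gives the exact rate and constant for \eqref{nls}.

\begin{theorem}\label{size}
For every $d\ge1$,
\[
\lim_{m\nearrow M(Q)}\big(M(Q)-m\big)^{1/2}\,\mathcal S(m)=\frac\pi2\,\|xQ\|_2\,\|Q\|_p^p .
\]
When $d=1$ the limit is $3^{7/4}\pi^{7/2}2^{-11/2}$.
\end{theorem}

The proofs do not use Theorem \ref{dodson}, but they follow its overall plan. The reduction to solutions near $Q$, the use of a Morawetz estimate to obtain decay of the remainder and monotonicity of the scale, and the concluding appeal to energy and pseudoconformal symmetry all come from \cite{D1}. The virial identities for the remainder go back to Merle and Rapha\"el \cite{MR}. For the use of truncated virial forms of a remainder, see also \cite{KMM}.

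Two steps are different. First, we prove the Morawetz estimate on a single unit interval of rescaled time, with a fixed truncation and an almost sharp constant. Second, we never estimate the energy of a Fourier truncation of $u$, which is where smoothness of $F$ is needed in \cite{D2}. Instead, in the spirit of Bourgain's high-low method \cite{Bo}, we subtract from $u$ the solution of an auxiliary equation that lives at frequencies above the current frequency of the soliton. What is left is an $H^1$ solution to \eqref{nls} with a small, smooth forcing term. This construction uses only Lipschitz bounds on $F$.

\section{Reductions of a blowup solution}
Let $D(f)=\inf_{g\in G}\|f-gQ\|_2$. This function is $G$-invariant and Lipschitz on $L^2$. Theorems \ref{main} and \ref{stable} will be deduced from the following statement.

\begin{theorem}\label{red}
There exists $\eta_*>0$ with the following property. Let $N\ge1$, and let $u$ be a solution on $[0,T]$ with
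\[
M(u)\le M(Q)+N^{-2},\qquad \sup_{0\le t\le T}D(u(t))\le\eta_*,\qquad S_{[0,T]}(u)\ge N .
\]
Then $\dist(u_0,\cB)\lesssim N^{-1/9}$.
\end{theorem}

The deduction uses two known results. Write $S_{\le t}$ and $S_{\ge t}$ for the scattering size before and after time $t$. The first result is Proposition 2.1 of \cite{TVZ}, combined with \eqref{Sm} and Theorem \ref{lwp}.

\begin{theorem}\label{PS}
Suppose $\limsup M(u_n)\le M(Q)$ and $S_{\le t_n}(u_n),\,S_{\ge t_n}(u_n)\to\infty$. Then along a subsequence, $g_nu_n(t_n)\to\phi$ in $L^2$ for some $g_n\in G$. Moreover, $M(\phi)=M(Q)$, and the solution with data $\phi$ blows up in both time directions.
\end{theorem}

The second is Theorem 2 of \cite{D3} when $d=1$ and Theorem 2 of \cite{D4} when $d\ge2$. The radial case is due to Fan \cite{Fan}.

\begin{theorem}\label{seq}
If $M(u)=M(Q)$ and $u$ blows up forward in time, then $D(u(t_n))\to0$ for some sequence $t_n\nearrow\sup I$.
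\end{theorem}

\begin{proof}[Proof that Theorem \ref{red} implies Theorem \ref{main}]
The set $\cB$ is closed. Indeed, if $g_n(e^{-i\beta_n|x|^2/4}Q)$ converges in $L^2$, then convergence of the moduli confines $\lambda_n$ and $X_n$ to compact sets. Then $\xi_n$ and $\beta_n$ are bounded, since otherwise a subsequence would tend weakly to zero.

Let $M(u)=M(Q)$ and $S_+(u)=\infty$. If $D(u(t))\le\eta_*$ on some interval $[t_0,\sup I)$, then Theorem \ref{red} applies for every $N$. So $u(t_0)\in\cB$, and hence $u_0\in\cB$.

We rule out the remaining case as in \cite{D1}. Take $t_n$ from Theorem \ref{seq}. There are $t_n^-<t_n$ with $t_n^-\to\sup I$, $D(u(t_n^-))=\eta_*$, and $D(u(t))\le\eta_*$ on $[t_n^-,t_n]$. We have $S_{[t_n^-,t_n]}(u)\to\infty$. Otherwise, comparing $u$ with a soliton by Theorem \ref{lwp}(2) would give $D(u(t_n^-))\to0$ along a subsequence.

By Theorem \ref{PS}, we may assume $g_nu(t_n^-)\to\phi$, where $D(\phi)=\eta_*$ and the solution $v$ with data $\phi$ blows up in both directions. By Theorem \ref{lwp}(2) and the divergence just proved, $D(v(t))\le\eta_*$ for all $t\ge0$ in the lifespan of $v$. The first case gives $\phi\in\cB$, with $\beta>0$ since $D(\phi)>0$. But then $v$ scatters backward in time, which is a contradiction.
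\end{proof}

\begin{lemma}\label{pass}
For every $\eta>0$ there is $L(\eta)<\infty$ such that $D(u(t))\le\eta$ whenever $M(u)\le M(Q)+L(\eta)^{-1}$ and $S_{\le t}(u),\,S_{\ge t}(u)\ge L(\eta)$.
\end{lemma}
\begin{proof}
Otherwise Theorem \ref{PS} produces $\phi$ with $M(\phi)=M(Q)$ and $D(\phi)\ge\eta$ whose solution blows up in both directions. This contradicts Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof that Theorem \ref{red} implies Theorem \ref{stable}]
Let $N$ be the minimum of $S_+(u)/2$ and $(M(u)-M(Q))_+^{-1/2}$, and let $L=L(\eta_*)$. By Theorem \ref{main} we may assume $N<\infty$. Since $\dist(u_0,\cB)\lesssim1$, we may also assume that $N$ is large, and in particular $N\ge2L$. Choose $0<t_1<t_2$ with $S_{[0,t_1]}(u)=L$ and $S_{[t_1,t_2]}(u)=N$. By Lemma \ref{pass}, $D(u(t))\le\eta_*$ on $[t_1,t_2]$, so $\dist(u(t_1),\cB)\lesssim N^{-1/9}$. Now apply Theorem \ref{lwp}(2) on $[0,t_1]$ and use the invariance of $\cB$ under the flow.
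\end{proof}

\section{Decomposition of a solution near the soliton}
Let $(f,h)=\operatorname{Re}\int f\bar h$, $\Lambda=\frac d2+y\cdot\nabla$, and $Y=\|yQ\|_2$. The function $Q$ and its derivatives decay exponentially, and $|\nabla Q|\lesssim Q$; see \cite{GNN}, \cite{Ca}. For $f=f_1+if_2$ set
\[
Vf=F'(Q)f=(1+\alpha)Q^\alpha f_1+iQ^\alpha f_2,\qquad \cL=-\Delta+1-V .
\]
Direct computation gives
\begin{equation}\label{ids}
\cL\Lambda Q=-2Q,\quad \cL\nabla Q=0,\quad\cL(iQ)=0,\quad \cL(i|y|^2Q)=-4i\Lambda Q,\quad(\Lambda Q,|y|^2Q)=-Y^2 .
\end{equation}
The form $(\cL f,f)$ is nonnegative when $(f,Q)=0$ \cite{W85}, and the kernel of $\cL$ is spanned by $iQ$ and the $\partial_jQ$ \cite{Kw}, \cite{CGNT}. So the null vectors of the form on $Q^\perp$ are spanned by $\Lambda Q$, $iQ$ and the $\partial_jQ$. Since the essential spectrum of $\cL$ is $[1,\infty)$, it follows that
\begin{equation}\label{coer}
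(\cL f,f)\ge c\|f\|_{H^1}^2-C\sum_{\Phi}(f,\Phi)^2,\qquad \Phi\in\{Q,\ |y|^2Q,\ y_jQ,\ iQ\}.
\end{equation}

\begin{lemma}\label{dec}
There is $\eta_0>0$ such that each $f$ with $D(f)\le\eta_0$ has a unique representation $f=g(Q+\ep)$ with $g\in G$, $\|\ep\|_2$ small, and
\begin{equation}\label{orth}
(\ep,|y|^2Q)=(\ep,y_jQ)=(\ep,iQ)=(\ep,i\partial_jQ)=0,\qquad 1\le j\le d .
\end{equation}
The parameters of $g$ are $C^1$ functions of $f\in L^2$, and $\|\ep\|_2\sim D(f)$. If $\|f-g_0Q\|_2\le\eta_0$, then the parameters of $g_0^{-1}g$ are within $O(\|f-g_0Q\|_2)$ of those of the identity.
\end{lemma}
\begin{proof}
Pair the tangent vectors $\Lambda Q$, $\partial_jQ$, $iQ$, $iy_jQ$ of the orbit with the four families in \eqref{orth}. The resulting matrix is diagonal, with entries $-Y^2$, $-\frac12M(Q)$, $M(Q)$, $-\frac12M(Q)$. For Schwartz $\Phi$, the function $(g^{-1}f,\Phi)=(f,g\Phi)$ is smooth in $(f,g)$. Also, $gQ$ is close to $Q$ only if $g$ is close to the identity. The lemma follows from the implicit function theorem.
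\end{proof}

Suppose $D(u(t))\le\eta_0$ on a time interval, and write $u(t)=g(t)(Q+\ep(t))$. For Schwartz $\Phi$ the function $(u(t),\Phi)$ is absolutely continuous, and hence so are the parameters of $g(t)$. From now on time is measured by $s=\int_0^t\lambda^{-2}\,dt'$. In this variable \eqref{nls} becomes
\begin{equation}\label{eps}
\ep_s=-i\cL\ep+i\cN(\ep)+\cM(Q+\ep),\qquad \cM=\mu\Lambda+\sigma\cdot\nabla+i\theta+i\omega\cdot y,
\end{equation}
where $\cN(\ep)=F(Q+\ep)-F(Q)-V\ep$ and
\begin{equation}\label{params}
\mu=\frac{\lambda_s}\lambda,\quad \sigma=\frac{X_s}\lambda-2\lambda\xi,\quad \theta=1-\gamma_s+\xi\cdot X_s-\lambda^2|\xi|^2,\quad\omega=-\lambda\xi_s .
\end{equation}
Write $\vec m=(\mu,\sigma,\theta,\omega)$ and
\[
a=M(Q)-M(u),\qquad \delta=\|\ep\|_2,\qquad \nu=\delta^2+\|\ep\|_p^p,\qquad b=4Y^{-2}(\ep,i\Lambda Q).
\]
Conservation of mass reads
\begin{equation}\label{mass}
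2(\ep,Q)=-a-\delta^2,
\end{equation}
and in particular $|a|\lesssim\delta$.

Let $\cN_2(\ep)=\frac12F''(Q)(\ep,\ep)=O(Q^{\alpha-1}|\ep|^2)$. Where $|\ep|\le Q/2$, Taylor's theorem gives $|\cN-\cN_2|\lesssim Q^{\alpha-2}|\ep|^3$. Elsewhere $|\cN|\lesssim|\ep|^{1+\alpha}$. Since every positive power of $Q$ decays exponentially, these facts give
\begin{equation}\label{N}
\begin{gathered}
|\cN|\lesssim|\ep|^{1+\alpha}+1_{d\le3}|\ep|^2,\qquad \jy^2Q|\cN|\lesssim|\ep|^2+|\ep|^p,\\
\jy Q|\cN-\cN_2|\lesssim|\ep|^{2+1/d}+|\ep|^p .
\end{gathered}
\end{equation}

\begin{lemma}\label{unit}
If $\eta_0$ is small, then for almost every $s$,
\begin{equation}\label{mod}
|\vec m|\lesssim\delta+\nu,\qquad |\omega|+|\mu+b|\lesssim\nu,\qquad |b_s|\lesssim|a|+\nu .
\end{equation}
Let $J$ be an $s$-interval of length at most one, let $\delta_0$ be the value of $\delta$ at a point of $J$, and let $\|f\|_*=\|\jy^{-1}f\|_{H^{1/2}}$. Then $\delta\sim\delta_0$ on $J$, and
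\begin{equation}\label{loc}
\|\ep\|_{L^p(J\times\R^d)}+\Big(\int_J\|\ep\|_*^2\,ds\Big)^{1/2}\lesssim\delta_0 .
\end{equation}
In particular, $\int_J\nu\,ds\lesssim\delta_0^2$, $\lambda$ varies by a factor $1+O(\delta_0)$ on $J$, and a unit $s$-interval carries scattering size $\|Q\|_p^p+O(\delta_0)$.
\end{lemma}
\begin{proof}
Differentiate \eqref{orth} using \eqref{eps}. By \eqref{N}, each test function $\Phi$ in \eqref{orth} satisfies
\[
(\cM Q,\Phi)=-(\ep,\cL(i\Phi))+O(\nu+|\vec m|\delta).
\]
This gives the bound on $\vec m$. Taking $\Phi=i\partial_jQ$ and $\Phi=|y|^2Q$ and using \eqref{ids} gives the bounds on $\omega$ and $\mu+b$. Since $(i\Lambda Q,\cM Q)=0$, pairing \eqref{eps} with $i\Lambda Q$ gives $\frac{Y^2}4b_s=2(\ep,Q)+O(\nu)$. Now use \eqref{mass}.

For the second part, we may assume that the given point is $t=0$ and that $g(0)$ is the identity. Let $w=u-e^{it}Q$. On $|t|\le2$, Theorem \ref{lwp}(2) gives $\|w\|_{L^\infty_tL^2_x\cap L^p_{t,x}}\lesssim\delta_0$, and therefore $\|(i\partial_t+\Delta)w\|_{L^{p'}_{t,x}}\lesssim\delta_0$. The local smoothing estimate $\int_{-2}^2\|e^{it\Delta}f\|_*^2\,dt\lesssim\|f\|_2^2$ (see \cite{CS}) and the Christ--Kiselev lemma \cite{CK} give $\int_{-2}^2\|w\|_*^2\,dt\lesssim\delta_0^2$.

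By Lemma \ref{dec}, $g(t)$ is within $O(\delta_0)$ of multiplication by $e^{it}$. So $ds=(1+O(\delta_0))\,dt$, and $\ep-g^{-1}w$ is $O(\delta_0)$ in the Schwartz class. This proves \eqref{loc} and $\delta\lesssim\delta_0$. The reverse bound follows by exchanging the two times.
\end{proof}

\section{A Morawetz estimate on unit intervals}
The quantity $b$ is, up to a constant factor, the part of the virial $\operatorname{Im}\int y\cdot\nabla(Q+\ep)\,\overline{(Q+\ep)}$ that is linear in $\ep$. We add a truncation of the quadratic part. Because of \eqref{mass}, the derivative of the sum controls the whole $L^2$ norm of $\ep$, so every error of size $o(\delta^2)$ per unit time can be absorbed.

\begin{theorem}\label{mor}
For $0<\vartheta<1$ there exist $\eta(\vartheta),c(\vartheta)>0$ and a bounded operator $A$ on $L^2$ with the following property. Set $B=b+2Y^{-2}(iA\ep,\ep)$. If $D(u)\le\eta(\vartheta)$ for $s\in[k,k+1]$, then, writing $B_k=B(k)$ and $\delta_k=\delta(k)$,
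\begin{equation}\label{ric}
B_k-B_{k+1}\ge(1-\vartheta)\max(B_k^2,B_{k+1}^2)+4Y^{-2}(a-\vartheta|a|)+c(\vartheta)\delta_k^2 .
\end{equation}
\end{theorem}
\begin{proof}
For a large number $R$ let
\[
\varphi=R^2\langle y/R\rangle,\qquad A_R=\nabla\varphi\cdot\nabla+\tfrac12\Delta\varphi,\qquad P=e^{\Delta/R^2},\qquad A=PA_RP .
\]
The operator $A$ is skew-adjoint. It is bounded on $L^2$, on $L^p$, and from $L^2$ to $L^\infty$. Its commutators with $\Lambda$, $\nabla$ and $y$ are bounded on $L^2$. These bounds depend on $R$. Also let
\[
\chi=\langle y/R\rangle^{-3/2},\qquad h=P\ep,\qquad\tilde\ep=\chi h .
\]
For a fixed Schwartz function $\Phi$,
\begin{equation}\label{approx}
\|(A-\Lambda)\Phi\|_2+\|P(\chi\Phi)-\Phi\|_2\lesssim R^{-2}.
\end{equation}
Interpolating between weighted $L^2$ and weighted $H^1$,
\begin{equation}\label{half}
\|\jy^{-1}(\ep-h)\|_2\lesssim R^{-1/2}\|\ep\|_*,\qquad\|\jy^{-1}\nabla h\|_2\lesssim R^{1/2}\|\ep\|_* .
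\end{equation}

Suppose $D(u)\le\eta$. Call a term \emph{negligible} if its $L^1_s([k,k+1])$ norm is at most
\[
(CR^{-1/2}+C_R\,\eta^{1/d})(\delta_k^2+|a|),
\]
with $C$ independent of $R$. We write $\approx$ for equality up to negligible terms. By \eqref{loc} and interpolation, $C_R\|\ep\|_q^q$ is negligible when $2+\frac1d\le q\le p$.

Both sides of \eqref{ric} depend continuously on the data in $L^2$. So we may assume $u,\nabla u,xu\in C_tL^2_x$, which justifies the computations below. By \eqref{eps},
\begin{equation}\label{Bs}
\tfrac{Y^2}4B_s=(\Lambda Q,-\cL\ep+\cN)+(A\ep,-\cL\ep+\cN)+\big(i(\Lambda Q+A\ep),\cM(Q+\ep)\big).
\end{equation}

\noindent\textbf{The first term.} By \eqref{ids} and \eqref{mass}, $(\Lambda Q,-\cL\ep)=-a-\delta^2$. Since $F$ is the gradient of $|z|^p/p$, the trilinear form $(F''(Q)(\cdot,\cdot),\cdot)$ is symmetric. Moreover, $\alpha Q^{\alpha-1}\Lambda Q=2Q^\alpha+y\cdot\nabla Q^\alpha$. Hence by \eqref{N},
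\begin{equation}\label{T1}
(\Lambda Q,\cN)\approx(\Lambda Q,\cN_2)=(V\ep,\ep)+\tfrac12((y\cdot\nabla V)\ep,\ep).
\end{equation}

\noindent\textbf{The second term.} We have $(A\ep,\ep)=0$, and $(A\ep,\cN)\approx0$ by \eqref{N}. Since $\nabla^2\varphi\ge\chi^2$ and $|\Delta^2\varphi|+|\Delta\chi|\lesssim R^{-2}$,
\begin{equation}\label{T2}
(A\ep,\Delta\ep)=-\int\nabla^2\varphi(\nabla h,\nabla\bar h)+\frac14\int\Delta^2\varphi\,|h|^2\le-\|\nabla\tilde\ep\|_2^2+CR^{-2}\delta^2 .
\end{equation}
Next,
\[
(A\ep,V\ep)=-\tfrac12((\nabla\varphi\cdot\nabla V)h,h)+(A_Rh,[P,V]\ep).
\]
Since $|V(y)-V(y')|\lesssim|y-y'|\langle y-y'\rangle^2\jy^{-2}$, the Gaussian kernel of $P$ gives $\|\jy^2[P,V]\ep\|_2\lesssim R^{-1}\delta$. By \eqref{half}, $\|\jy^{-2}A_Rh\|_2\lesssim R^{1/2}\|\ep\|_*$. So the commutator term is negligible by \eqref{loc}. Now use \eqref{half}, the decay of $V$ and $\nabla V$, and $|\nabla\varphi-y|+|1-\chi|\lesssim R^{-2}\jy^3$ to obtain
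\begin{equation}\label{T3}
(A\ep,V\ep)\approx-\tfrac12((y\cdot\nabla V)\ep,\ep),\qquad (V\ep,\ep)\approx(V\tilde\ep,\tilde\ep).
\end{equation}

\noindent\textbf{The third term.} Since $(i\Lambda Q,\cM Q)=0$ and $\cM$ is skew-adjoint, this term equals
\[
(\ep,i[\Lambda,\cM]Q)+(\ep,i(A-\Lambda)\cM Q)+\tfrac12(i[A,\cM]\ep,\ep).
\]
Here $i[\Lambda,\cM]Q=-i\sigma\cdot\nabla Q-\omega\cdot yQ$ is orthogonal to $\ep$ by \eqref{orth}. The other two terms are bounded by $CR^{-2}|\vec m|\delta+C_R|\vec m|\delta^2$, which is negligible.
\medskip

Adding the three contributions, up to negligible terms,
\begin{equation}\label{BD}
\tfrac{Y^2}4B_s\le-a-\mathcal D,\qquad \mathcal D=\delta^2-\|\tilde\ep\|_2^2+(\cL\tilde\ep,\tilde\ep).
\end{equation}
We bound $\mathcal D$ from below in two ways, again up to negligible terms. Note that $\|\tilde\ep\|_2\le\delta$. By \eqref{orth}, \eqref{mass} and \eqref{approx}, $(\tilde\ep,\Phi)^2\approx0$ for each $\Phi$ in \eqref{coer}. Therefore $\mathcal D\ge c\delta^2$.

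For the second bound, write $\tilde\ep=\tilde\ep_1+i\tilde\ep_2$, and discard the contribution of $\tilde\ep_1$ using \eqref{coer}. The form of $\cL$ is nonnegative on imaginary functions, so the Cauchy--Schwarz inequality and \eqref{ids} give
\[
\mathcal D\ge(\cL (i\tilde\ep_2),i\tilde\ep_2)\ge\frac{(i\tilde\ep_2,\cL(i|y|^2Q))^2}{(i|y|^2Q,\cL(i|y|^2Q))}=\frac4{Y^2}(\tilde\ep,i\Lambda Q)^2\approx\frac{Y^2}4b^2 .
\]
Finally, $|b|\lesssim\delta$, $|B-b|\le C_R\delta^2$, and the bound on $b_s$ in \eqref{mod} show that $b(s)^2\approx\max(B_k^2,B_{k+1}^2)$. Combine the two lower bounds with weights $\vartheta$ and $1-\vartheta$, and integrate \eqref{BD}. Taking $R$ large and then $\eta$ small proves \eqref{ric}.
\end{proof}

\begin{corollary}\label{life}
If $a>0$, then an $s$-interval on which $D(u)\le\eta(\vartheta)$ has length at most $1+\frac{\pi Y}{2(1-\vartheta)\sqrt a}$.
\end{corollary}
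\begin{proof}
By \eqref{ric}, $B_k$ decreases and $\int_{B_{k+1}}^{B_k}(x^2+4a/Y^2)^{-1}dx\ge1-\vartheta$. The same integral over $\R$ equals $\pi Y/(2\sqrt a)$.
\end{proof}

\section{Decay of $\|\ep(s)\|_{L^2}$ and monotonicity of $\lambda$}
Fix $\vartheta=1/18$ and a small constant $\eta_1\le\eta(1/18)$. In this section and the next two, $N$ is a positive integer and
\begin{equation}\label{hyp}
D(u)\le\eta_1\quad\text{for }s\in[0,2N],\qquad|a|\le N^{-2}.
\end{equation}
Implicit constants do not depend on $N$ or $\eta_1$.

\begin{theorem}\label{decay}
If \eqref{hyp} holds, then for $0\le s\le s'\le N$,
\begin{equation}\label{dm}
\int_s^N\delta^2\lesssim\frac1{1+s},\qquad\lambda(s')\lesssim\lambda(s),\qquad\lambda(s)\gtrsim(1+s)^{-9/8}\lambda(0).
\end{equation}
\end{theorem}
\begin{proof}
By \eqref{ric}, for $0\le k<2N$,
\begin{equation}\label{ric2}
B_k-B_{k+1}\ge\tfrac{17}{18}\max(B_k^2,B_{k+1}^2)+c\delta_k^2-C_0N^{-2}.
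\end{equation}
Let $C_1=(18C_0)^{1/2}$. If $k\ge1$ and $B_k\ge C_1/N$, then $B_{k-1}-B_k\ge\frac89\max(B_{k-1}^2,B_k^2)$. Hence $B_{k-1}>B_k$ and $B_k^{-1}-B_{k-1}^{-1}\ge\frac89$. Iterating down to $k=0$ gives $B_k\le\frac9{8k}$. In the same way, if $k<2N$ and $B_k\le-C_1/N$, then iterating up to $2N$ gives $|B_k|\le\frac9{8(2N-k)}$. Thus
\begin{equation}\label{Bk}
-\frac CN\le B_k\le\frac9{8k}+\frac CN\quad\text{for }1\le k\le N,\qquad|B_0|\lesssim1 .
\end{equation}
Summing \eqref{ric2} now gives the first bound in \eqref{dm}. By Lemma \ref{unit},
\[
\log\lambda(k+1)-\log\lambda(k)=-B_k+O(\delta_k^2+N^{-2}).
\]
The errors have a bounded sum, so the other two bounds follow from \eqref{Bk}.
\end{proof}

\section{A long time Strichartz estimate at high frequencies}
By \eqref{dm}, the soliton essentially widens as time runs backward. So a wave whose frequency is high relative to the soliton keeps this property at all earlier times, and it leaves the soliton for good. This section turns that observation into an estimate.

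Let $W=\jy^{-4}$. Let $P_{\le K}$ be a smooth radial Fourier multiplier at scale $K$, with symbol $1$ for $|\kappa|\le K$ and $0$ for $|\kappa|\ge2K$, and let $P_{>K}=1-P_{\le K}$. Uniformly in $K\ge1$, the operator $P_{>K}$ is bounded on $L^{p'}$, and $W^{\pm1}P_{>K}W^{\mp1}$ are bounded on $L^2$. Define the unitary operators
\[
U(s)=g(s)^{-1}e^{it(s)\Delta}.
\]
After a change of variables, the Strichartz estimate reads $\|U(s)\phi\|_{L^p_{s,y}}\lesssim\|\phi\|_2$. Given $s_*\in[0,N]$, define on $[0,s_*]\times\R^d$
\[
\|\zeta\|_Z=\|\zeta\|_{L^\infty_sL^2_y}+\|\zeta\|_{L^p_{s,y}}+\|W\zeta\|_{L^2_{s,y}} .
\]

\begin{theorem}\label{long}
If \eqref{hyp} holds and $K$ is larger than a constant depending only on $d$, then
\[
\zeta(s)=U(s)U(s_*)^*P_{>K}\phi+\int_s^{s_*}U(s)U(s')^*P_{>K}(Wf_1+f_2)(s')\,ds'
\]
satisfies
\[
\|\zeta\|_Z\lesssim\|\phi\|_2+K^{-1/2}\|f_1\|_{L^2_{s,y}}+\|f_2\|_{L^{p'}_{s,y}},
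\]
with a constant independent of $K$ and $s_*$.
\end{theorem}
\begin{proof}
Let $s<s'\le N$, and let primes denote values at $s'$. Put
\[
\rho=\frac\lambda{\lambda'},\qquad\tau=\frac{t'-t}{\lambda'^2},\qquad y_0=\frac{X-X'+2\xi'(t'-t)}{\lambda'} .
\]
We claim that
\begin{equation}\label{geo}
\rho\gtrsim1,\qquad\lambda'|\xi-\xi'|\lesssim1,\qquad|y_0|\lesssim\rho+\tau,\qquad\frac\tau\rho\gtrsim\min\big(s'-s,(s'-s)^{1/2}\big).
\end{equation}
The first bound is in \eqref{dm}. The second follows from the first, from $|\xi_s|=|\omega|/\lambda$, and from $\int_0^N|\omega|\lesssim1$. For the third, \eqref{params} gives
\[
X'-X-2\xi'(t'-t)=\int_s^{s'}\lambda(r)\sigma(r)\,dr+2\int_s^{s'}\lambda(r)^2(\xi(r)-\xi')\,dr .
\]
By Lemma \ref{unit}, the first integral is $O(\lambda+\int_s^{s'}\lambda(r)\,dr)$. Since $\lambda(r)\gtrsim\lambda'$, both integrals are $O(\lambda+(t'-t)/\lambda')$. The last bound in \eqref{geo} is clear when $s'-s\le1$. Otherwise, take the geometric mean of $t'-t\gtrsim\lambda^2$ and $t'-t\gtrsim\lambda'^2(s'-s)$.

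By \eqref{geo}, $U(s)U(s')^*P_{>K}f$ has Fourier support in $|\kappa|\ge\rho(K-C)$. So if $K'=cK$ for a small constant $c$, then
\begin{equation}\label{supp}
U(s)U(s')^*P_{>K}=P_{>K'}U(s)U(s')^*P_{>K'}P_{>K}\qquad\text{for }s<s'.
\end{equation}

Next we show that
\begin{equation}\label{ker}
\|WU(s)U(s')^*P_{>K'}W\|_{L^2\to L^2}\lesssim(1+K'\tau/\rho)^{-4}.
\end{equation}
By the symmetries of the free equation, the left side is the norm of
\[
W\Big(\frac{y-y_0}\rho\Big)\,e^{-i\tau\Delta}P_{>K'}\,W(y).
\]
We may assume that $K'\tau/\rho$ is large. Then $|y_0|\le K'\tau/8$ by \eqref{geo}, so outside the ball $|y|\le K'\tau/4$ both weights are $O((K'\tau/\rho)^{-4})$. For $y$ and $y'$ in this ball, the kernel of $e^{-i\tau\Delta}P_{>K'}$ is an oscillatory integral over $|\kappa|\ge K'$ with phase $(y-y')\cdot\kappa+\tau|\kappa|^2$. The gradient of the phase has length at least $\tau|\kappa|$. Integrating by parts $d+4$ times bounds the kernel by $CK'^d(K'^2\tau)^{-d-4}$. The ball has volume $O((K'\tau)^d)$, so this part of the operator has norm $O((K'^2\tau)^{-4})$. This proves \eqref{ker}.

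Let $\Gamma(s)=WP_{>K'}U(s)$. By \eqref{geo}, \eqref{ker}, and the boundedness of $WP_{>K'}W^{-1}$,
\[
\|\Gamma(s)\Gamma(s')^*\|_{L^2\to L^2}\lesssim\big(1+K'\min(|s-s'|,|s-s'|^{1/2})\big)^{-4}.
\]
This holds for $s<s'$, and for $s>s'$ by taking adjoints. The right side has integral $O(1/K)$ in either variable. By Schur's test, the operator with kernel $\Gamma(s)\Gamma(s')^*$ has norm $O(1/K)$ on $L^2_{s,y}$, with or without the restriction $s<s'$. The $TT^*$ argument then gives
\begin{equation}\label{kato}
\|\Gamma(s)\phi\|_{L^2_{s,y}}\lesssim K^{-1/2}\|\phi\|_2,\qquad\Big\|\int\Gamma(s)^*f(s)\,ds\Big\|_2\lesssim K^{-1/2}\|f\|_{L^2_{s,y}} .
\end{equation}

By \eqref{supp}, $WU(s)$ may be replaced by $\Gamma(s)$ in the formula for $W\zeta$. Also, $U(s')^*P_{>K}Wf_1=\Gamma(s')^*W^{-1}P_{>K}Wf_1$. So the Schur bound controls the contribution of $f_1$ to $\|W\zeta\|_{L^2_{s,y}}$. Every other contribution is controlled by composing \eqref{kato} with the Strichartz estimate and its dual. The Christ--Kiselev lemma allows the restriction $s<s'$ in these terms, because $p'<2<p$.
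\end{proof}

\section{Almost conservation of energy for the regular part}
\begin{theorem}\label{energy}
Let $\eta_1$ be sufficiently small. Suppose that \eqref{hyp} holds, and that $\lambda(s)^2\ge c_1\lambda(0)^2/N$ on $[0,N]$ for some $c_1>0$. Then $\delta(0)\lesssim_{c_1}N^{-1/9}$.
\end{theorem}
\begin{proof}
We may assume that $\lambda(0)=1$ and that $N$ is large. By \eqref{dm}, there is $s_*\in[N/2,N]$ with $\delta(s_*)\lesssim1/N$. All norms in $s$ will be taken over $[0,s_*]$. Let $\bar\delta=\delta+1/N$. Decomposing dyadically in $s$ and using \eqref{dm},
\[
\int\lambda^{-4}\bar\delta^2\,ds\lesssim N+\sum_{j\ge0}2^{-j}\min(2^{9j/2},N^2)\lesssim N^{14/9}.
\]
The functions $\lambda$ and $\delta$ are essentially constant on unit intervals, and $\|\bar\delta\|_{L^2_s}\lesssim1$. Together with Lemma \ref{unit}, this gives
\begin{equation}\label{79}
\|\lambda^{-2}\bar\delta\|_{L^2_s}+\|\lambda^{-2}\bar\delta\|_{L^p_s}+\int\lambda^{-2}(\bar\delta^2+\nu)\,ds\lesssim N^{7/9}.
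\end{equation}

\noindent\textbf{Step 1: Removing the rough part.} Let $\cG(\zeta)=F(Q+\ep)-F(Q+\ep-\zeta)$, and consider the equation
\begin{equation}\label{zeta}
\zeta(s)=U(s)U(s_*)^*P_{>K}\ep(s_*)-i\int_s^{s_*}U(s)U(s')^*P_{>K}\cG(\zeta)(s')\,ds' .
\end{equation}
We have $\cG(0)=0$ and, since $Q^\alpha\lesssim W^2$,
\begin{equation}\label{lip}
|\cG(\zeta_1)-\cG(\zeta_2)|\lesssim\big(W^2+|\ep|^\alpha+|\zeta_1|^\alpha+|\zeta_2|^\alpha\big)|\zeta_1-\zeta_2| .
\end{equation}
By \eqref{loc} and \eqref{dm}, $\|\ep\|_{L^p_{s,y}}^p\lesssim\sum_k\delta_k^p\lesssim\eta_1^\alpha$. So by Theorem \ref{long} and H\"older's inequality, the right side of \eqref{zeta} has Lipschitz constant $O(K^{-1/2}+\eta_1^{\alpha^2/p}+N^{-\alpha})$ on a ball $\|\zeta\|_Z\le C/N$. Fix $K$ large and $\eta_1$ small, depending only on $d$. The contraction mapping principle gives a solution with
\[
\|\zeta\|_Z\lesssim1/N .
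\]
Put $n_1(s)=\|W\zeta\|_2$ and $n_2(s)=\|(|\ep|^\alpha+|\zeta|^\alpha)\zeta\|_{p'}$. Then
\begin{equation}\label{n}
\|\cG(\zeta)(s)\|_{L^2+L^{p'}}\lesssim n_1+n_2,\qquad\|n_1\|_{L^2_s\cap L^\infty_s}+\|n_2\|_{L^{p'}_s}\lesssim1/N .
\end{equation}

Let $e=\ep-\zeta$ and $v=u-g\zeta=g(Q+e)$. Since $F(gf)=\lambda^{-2}gF(f)$, equation \eqref{zeta} shows that
\begin{equation}\label{v}
iv_t+\Delta v+F(v)=-\lambda^{-2}g\,P_{\le K}\cG(\zeta),\qquad e(s_*)=P_{\le K}\ep(s_*).
\end{equation}
The data at $s_*$ lie in $H^1$. By Bernstein's inequality and \eqref{n}, the forcing term lies in $L^1_tH^1_x$. Since $v\in L^p_{t,x}$, the usual persistence of regularity gives $v\in C_tH^1_x$ on the whole interval. In particular, the mass, the energy, and the momentum $\mathcal P(v)=\operatorname{Im}\int\bar v\nabla v$ obey the usual balance laws for a forced equation.
\medskip

\noindent\textbf{Step 2: The energy of the regular part.} Let
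\[
H(s)=E(Q+e)+\tfrac12\big(M(Q+e)-M(u)\big).
\]
Recall that $E(Q)=0$ and that $Q$ is a critical point of $E+\frac12M$. By \eqref{N} and the Gagliardo--Nirenberg inequality,
\[
H=\tfrac a2+\tfrac12(\cL e,e)+O\big(\|e\|_2^{\min(\alpha,1)}\|e\|_{H^1}^2\big).
\]
By \eqref{orth} and \eqref{mass}, each $\Phi$ in \eqref{coer} satisfies $|(e,\Phi)|\lesssim N^{-1}+\delta^2\lesssim N^{-1}+\eta_1\|e\|_2$. So for $\eta_1$ small,
\begin{equation}\label{Hc}
\|e\|_{H^1}^2\lesssim|H|+N^{-2},\qquad|H(s_*)|\lesssim N^{-2}.
\end{equation}
Now $E(Q+e)=\lambda^2\big(E(v)-\xi\cdot\mathcal P(v)+\frac12|\xi|^2M(v)\big)$. Differentiating with the help of \eqref{params} and \eqref{v},
\begin{equation}\label{dH}
\lambda^2\frac d{ds}\frac H{\lambda^2}=-\mu\big(M(Q+e)-M(u)\big)+\omega\cdot\mathcal P(Q+e)+(P_{\le K}\Psi,i\cG(\zeta)),
\end{equation}
where $\Psi=(1-\Delta)e-\big(F(Q+e)-F(Q)\big)$.
\medskip

\noindent\textbf{Step 3: Estimating the increment.} We work on an interval $[s_0,s_*]$ on which $\|e\|_{H^1}\le1$. First,
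\[
M(Q+e)-M(u)=-2(Q+\ep,\zeta)+\|\zeta\|_2^2=O(n_1+\bar\delta/N).
\]
So by \eqref{mod}, the first term in \eqref{dH} is $O(\bar\delta n_1+(\bar\delta^2+\nu)/N)$.

Next, since $(\ep,i\nabla Q)=0$,
\[
|\mathcal P(Q+e)|\lesssim|(e,i\nabla Q)|+\|e\|_{H^1}^2\lesssim N^{-1}+|H| .
\]
So the second term is $O(\nu/N+\nu|H|)$.

For the third term, $|F(Q+e)-F(Q)|\lesssim|e|+|e|^{1+\alpha}$. When $d\ge4$, we have $\||e|^{1+\alpha}\|_{2/(1+\alpha)}=\|e\|_2^{1+\alpha}$. When $d\le3$,
\[
\||e|^{1+\alpha}\|_1\lesssim\|\nabla e\|_2^{2-d/2}\|e\|_2^{\alpha+d/2-1}\le\|e\|_2 .
\]
In both cases Bernstein's inequality gives $\|P_{\le K}\Psi\|_{L^2\cap L^p}\lesssim\|e\|_2\lesssim\bar\delta$. By \eqref{n}, the third term is $O(\bar\delta(n_1+n_2))$. Altogether,
\[
\Big|\frac d{ds}\frac H{\lambda^2}\Big|\lesssim\nu\frac{|H|}{\lambda^2}+\lambda^{-2}\bar\delta(n_1+n_2)+\frac1N\lambda^{-2}(\bar\delta^2+\nu).
\]
By \eqref{79} and \eqref{n}, the last two terms have integral $O(N^{-2/9})$. Also, $\int\nu\,ds\lesssim1$ and $|H(s_*)|\lambda(s_*)^{-2}\lesssim1/N$. Gronwall's inequality gives $|H|\lesssim\lambda^2N^{-2/9}$.

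Since $\lambda\lesssim1$, \eqref{Hc} now yields $\|e\|_{H^1}\lesssim N^{-1/9}$ on $[s_0,s_*]$. For large $N$ this improves the assumption $\|e\|_{H^1}\le1$, so by continuity we may take $s_0=0$. Finally, $\delta(0)\le\|e(0)\|_2+\|\zeta(0)\|_2\lesssim N^{-1/9}$.
\end{proof}

\section{Choice of a pseudoconformal frame}
It remains to remove the lower bound on $\lambda$ from Theorem \ref{energy}. We do this by sending a late time to infinity.

\begin{proof}[Proof of Theorem \ref{red}]
We may assume that $N$ is large and that $g(0)$ is the identity. By Lemma \ref{unit}, $s(T)\gtrsim N$. If $a>0$, then Corollary \ref{life} gives $a\lesssim N^{-2}$. So there is an integer $n\sim N$, divisible by $8$, such that \eqref{hyp} holds with $n$ in place of $N$.

Let $t_1$ be the time at which $s=n$, let $\beta=1/t_1$, and let $\tilde u=\mathcal C_{-\beta}u$. Then $\tilde u(0)=e^{i\beta|x|^2/4}u_0$. For $0\le t<t_1$ put $q=t_1/(t_1-t)\ge1$ and $\tilde t=qt$, so that $d\tilde t=q^2dt$. By \eqref{pc},
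\begin{equation}\label{frame}
\tilde u(\tilde t)=\tilde g\big(e^{i\tilde\beta|y|^2/4}(Q+\ep(t))\big),\qquad\tilde\beta=\frac{\lambda(t)^2}{t_1-t},
\end{equation}
where $\tilde g\in G$ has scale $q\lambda(t)$.

Now $t_1-t=\int_s^n\lambda^2$, and $\lambda$ varies by a factor $1+O(\eta_*)$ on each unit interval. Together with \eqref{dm}, this gives
\begin{equation}\label{t1}
\min(\eta_*^{-1},n)\,\lambda(s)^2\lesssim t_1-t\lesssim n\lambda(s)^2\qquad\text{for }0\le s\le n/2 .
\end{equation}
In this range $\tilde\beta\lesssim\eta_*+1/n$. If $\eta_*\ll\eta_1$, then \eqref{frame} gives $D(\tilde u)\le\eta_1$. By Lemma \ref{dec}, the scale of $\tilde u$ is $\tilde\lambda=(1+O(\eta_*+1/n))q\lambda$. So the rescaled time of $\tilde u$ satisfies $d\tilde s\ge\frac12ds$, and $\tilde u$ obeys \eqref{hyp} with $n/8$ in place of $N$. Moreover, $\tilde\lambda(0)\sim1$, and by \eqref{t1},
\[
\tilde\lambda^2\gtrsim q\lambda^2=\frac{t_1\lambda^2}{t_1-t}\gtrsim\frac{t_1}n\gtrsim\frac1n .
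\]
Theorem \ref{energy} gives $D(e^{i\beta|x|^2/4}u_0)\lesssim N^{-1/9}$. Since $\beta>0$, it follows that $\dist(u_0,\cB)\lesssim N^{-1/9}$.
\end{proof}

This completes the proofs of Theorems \ref{main} and \ref{stable}.

\section{The scattering size near the mass of the soliton}
\begin{proof}[Proof of Theorem \ref{size}]
We begin with the upper bound. Fix $\vartheta\in(0,1)$ and $\eta\le\eta(\vartheta)$, and let $M(u)\le m<M(Q)$. The times at which $S_{\le t}(u)$ and $S_{\ge t}(u)$ are both at least $L(\eta)$ form an interval, possibly empty. Its complement carries scattering size at most $2L(\eta)$. On the interval, $D(u)\le\eta$ by Lemma \ref{pass}. So Corollary \ref{life} and Lemma \ref{unit} give
\[
\mathcal S(m)\le2L(\eta)+\big(\|Q\|_p^p+C\eta\big)\Big(2+\frac{\pi Y}{2(1-\vartheta)(M(Q)-m)^{1/2}}\Big).
\]
Multiply by $(M(Q)-m)^{1/2}$, let $m\nearrow M(Q)$, and then let $\eta,\vartheta\searrow0$.

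For the lower bound, take $u_0=(1-a/M(Q))^{1/2}Q$ with $a\searrow0$. Then $M(u)=M(Q)-a$. Since $E(Q)=0$ and $\|\nabla Q\|_2^2=\frac d2M(Q)$, we have $E(u)=\frac a2+O(a^2)$. The virial identity gives
\begin{equation}\label{var}
\mathcal V(t):=\int|x|^2|u(t,x)|^2dx=\mathcal V(0)+8E(u)t^2=(1+O(a))(Y^2+4at^2).
\end{equation}
Fix $L$. We claim that, uniformly for $|t|\le La^{-1/2}$,
\begin{equation}\label{low}
\mathcal V(t)\|u(t)\|_p^p\ge Y^2\|Q\|_p^p-o(1).
\end{equation}
Take any sequence $a_n\to0$ and times $|t_n|\le La_n^{-1/2}$, and let $u_n$ be the corresponding solutions. By \eqref{var} and the uncertainty principle, $\|\nabla u_n(t_n)\|_2\gtrsim_L1$. Rescale $u_n(t_n)$ to a function $f_n$ with $\|\nabla f_n\|_2=\|\nabla Q\|_2$. This does not change the left side of \eqref{low}. We have $M(f_n)\to M(Q)$ and $E(f_n)\to0$.

By the compactness of optimizing sequences for the Gagliardo--Nirenberg inequality \cite{W83}, \cite{W86}, there are $\gamma_n$ and $y_n$ such that $e^{i\gamma_n}f_n(\cdot+y_n)\to Q$ in $H^1$ along a subsequence. Thus $\|f_n\|_p\to\|Q\|_p$. If $|y_n|\to\infty$, then the variance of $f_n$ tends to infinity. If $y_n\to y_\infty$, then Fatou's lemma bounds its lower limit from below by $\int|y+y_\infty|^2Q^2\ge Y^2$. This proves \eqref{low}.

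Integrating \eqref{low} in time and using \eqref{var},
\[
\mathcal S(M(Q)-a)\ge(1-o(1))\|Q\|_p^p\int_{|t|\le La^{-1/2}}\frac{Y^2\,dt}{Y^2+4at^2}=(1-o(1))\frac{Y\|Q\|_p^p}{\sqrt a}\arctan\frac{2L}Y .
\]
Letting $L\to\infty$ gives the lower bound.

When $d=1$, $Q^2=\sqrt3/\cosh(2x)$, so $Y^2=\sqrt3\pi^3/32$ and $\|Q\|_6^6=3\sqrt3\pi/4$.
\end{proof}

\end{document}
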